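\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=red,linkcolor=blue,linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hbb}{\mathbb{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dS}{\partial\Sigma}
\newcommand{\fn}{f^{\frac{n}{n-1}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
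\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}

\begin{document}

\title[The Michael--Simon inequality in spaces of complex type]{The sharp Michael--Simon inequality in symmetric spaces of complex type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sharp Michael--Simon inequality is a Sobolev inequality on submanifolds. It implies that minimal submanifolds satisfy the Euclidean isoperimetric inequality. It is known up to codimension four in Euclidean space and in real hyperbolic space.

We prove it, in the same range of codimensions and with its equality case, in every nonpositively curved symmetric space of complex type, for instance in the space of positive definite Hermitian matrices of any size. The main step is an exact form of the Alexandrov--Bakelman--Pucci estimate on normal bundles. It is obtained by replacing affine functions with plurisubharmonic functions on the flag manifold.
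\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{10cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section*{Introduction}

\subsubsection*{The Michael--Simon inequality in Euclidean space}
Let $\Sigma$ be a compact submanifold of dimension $n\ge 2$ in $\R^{n+m}$, possibly with boundary. Let $\II$ be its second fundamental form and $H=\tr\II$ its mean curvature vector. W.~Allard \cite{Allard} and J.~Michael and L.~Simon \cite{Michael-Simon} showed that $\Sigma$ carries a Sobolev inequality in which its geometry enters only through $H$. The sharp form is due to S.~Brendle \cite{Brendle}: for $m\le 2$ and every positive smooth function $f$,
\begin{equation}\label{eqn-MS}
\int_\Sigma\sqrt{|\nabla f|^2+f^2|H|^2}+\int_{\dS}f\ \ge\ n\,\kappa_n^{\frac1n}\Bigl(\int_\Sigma \fn\Bigr)^{\frac{n-1}{n}},
\end{equation}
where $\kappa_n$ is the volume of the unit ball of $\R^n$. For $f=1$ and $H=0$, this is the isoperimetric inequality for minimal submanifolds. B.-X.~Han and Z.-F.~Xu \cite{Han-Xu} extended \eqref{eqn-MS} to $m\le4$. For surfaces, Y.~Li, Y.~Wu and J.~Zhou \cite{Li-Wu-Zhou} proved the isoperimetric inequality in every codimension by another method.

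Brendle's proof adapts X.~Cabr\'e's use of the Alexandrov--Bakelman--Pucci (ABP) method \cite{Cabre}. One solves a Neumann problem on $\Sigma$ and touches the solution $u$ from below by affine functions. Their slopes have the form $\nabla u(x)+y$ with $y$ normal to $\Sigma$, and they fill the unit ball. The equation bounds the Jacobian of $(x,y)\mapsto\nabla u(x)+y$, and one concludes by integrating over the normal spaces. To reach codimension four, Han and Xu use two further facts: almost every slope is reached exactly once, and the slopes reached at a given point form a convex set.

\subsubsection*{The nonpositively curved setting}
D.~Hoffman and J.~Spruck \cite{Hoffman-Spruck} proved \eqref{eqn-MS} with a non-optimal constant in every Cartan--Hadamard manifold. The problem we consider is whether the Euclidean constant remains valid there. For $m=0$ this is the Cartan--Hadamard conjecture, which has recently been proved \cite{OpenAI-1}; see also \cite{Chen-Ghomi-Wang}. The sharp filling inequality of \cite{OpenAI-2} covers area-minimizing submanifolds, but does not apply to other minimal submanifolds. J.~Choe \cite{Choe} treated minimal surfaces with one or two boundary components.

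Two recent works are closest to ours. D.~Impera, M.~Rimoldi and G.~Veronelli \cite{IRV} proved \eqref{eqn-MS} in real hyperbolic space for $m\le4$. Their argument rests on the sign of the divergence of a cofactor field, which they compute in constant curvature. M.~Ghomi and J.I.~Stavroulakis \cite{Ghomi-Stavroulakis} used Thom forms to obtain a sharp ABP estimate for open sets in Cartan--Hadamard manifolds of dimension at most four and in symmetric spaces of complex type. As far as we know, \eqref{eqn-MS} was open in positive codimension in every irreducible symmetric space of noncompact type other than the real hyperbolic spaces.

By a \emph{symmetric space of complex type} we mean a quotient $X=G/K$ with a $G$-invariant Riemannian metric, where $K$ is a compact connected Lie group and $G$ is its complexification. These spaces are the products of a Euclidean space and of spaces $G_i/K_i$ with $G_i$ complex simple. Examples are $\Hbb^3$, the spaces $SL_N(\C)/SU(N)$, and the cones of positive definite Hermitian matrices. We prove the following.

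\begin{theorem}\label{thm-main}
Let $X$ be a symmetric space of complex type of dimension $n+m$, with $n\ge2$ and $m\le4$. Let $\Sigma$ be a compact $n$-manifold immersed in $X$, with smooth and possibly empty boundary. Then \eqref{eqn-MS} holds for every positive smooth function $f$ on $\Sigma$, and its constant is optimal. Equality holds if and only if $f$ is constant and $\Sigma$ is a round ball in a flat totally geodesic subspace of $X$.
\end{theorem}

The theorem passes to totally geodesic subspaces, as long as the total codimension is at most four. Now $\Hbb^2\subset\Hbb^3$ has codimension one, and $SL_3(\R)/SO(3)\subset SL_3(\C)/SU(3)$ has codimension three. So some spaces which are not of complex type are covered too.

\begin{corollary}\label{cor-iso}
Let $X$ be a symmetric space of complex type, possibly a point. A compact immersed minimal submanifold $\Sigma$ of dimension $n\ge2$ satisfies
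$$
|\dS|^n\ge n^n\kappa_n|\Sigma|^{n-1}
$$
in each of the following cases:
\begin{enumerate}
\item $\Sigma$ has codimension at most $4$ in $X$;
\item $\Sigma$ has codimension at most $4-j$ in $(\Hbb^2)^j\times X$;
\item $\Sigma$ is a hypersurface of $\bigl(SL_3(\R)/SO(3)\bigr)\times X$.
\end{enumerate}
\end{corollary}

We do not settle the problem in the remaining symmetric spaces, nor in codimension five or more.

The proof shows that all the Euclidean facts recalled above survive in $X$, once the Hessian is corrected by an imaginary term. The complex structure of $G$ attaches to each tangent vector $\xi$ of $X$ a purely imaginary antisymmetric form $R_\xi$, which is linear in $\xi$; see \eqref{eqn-R}. Given $u\in C^2(\Sigma)$ and a point $(x,y)$ of the normal bundle $T^\perp\Sigma$, we set
\begin{equation}\label{eqn-Q}
\xi=\nabla u(x)+y\qquad\mbox{and}\qquad Q(x,y)=\nabla^2u-\langle\II,y\rangle-R_\xi|_{T_x\Sigma}.
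\end{equation}
In an orthonormal basis of $T_x\Sigma$, $Q$ is a Hermitian matrix. It depends affinely on $y$, and its trace is $\Delta u-\langle H,y\rangle$. A $K$-invariant function on the tangent space at the base point $o=K$ defines a function on every tangent space of $X$.

\begin{theorem}\label{thm-mass}
Let $\Sigma$ be a compact manifold immersed, with any codimension, in a symmetric space $X$ of complex type. Let $u\in C^2(\Sigma)$ satisfy $\partial_\nu u\ge1$ on $\dS$, where $\nu$ is the outer unit conormal. There is a Borel set $\cC\subset T^\perp\Sigma$ such that:
\begin{enumerate}
\item $Q\ge0$ on $\cC$;
\item each fibre $\cC\cap T^\perp_x\Sigma$ differs from a convex set by a null set of $T_x^\perp\Sigma$;
\item for every $K$-invariant Borel function $\psi\ge0$ on $T_oX$ which vanishes on $\{|\xi|\ge1\}$,
$$
\int_\cC\psi(\nabla u(x)+y)\,\det Q(x,y)\,dy\,dx=\int_{T_oX}\psi(\xi)\,d\xi .
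$$
\end{enumerate}
\end{theorem}

We prove this by transforming $u$ with a Busemann function as the cost, in the manner of optimal transport. (Legendre transforms built on Busemann functions appear in \cite{Hirai}.) The result is a family of functions on the flag manifold of $G$. The Jacobian of the associated map is too large, because Busemann functions have a nonzero Hessian. The excess is cancelled exactly by the complex Monge--Amp\`ere density of the transform. Passing to plurisubharmonic envelopes makes this density nonnegative, and its total mass is then a cohomological constant. Item (3) is in the spirit of the Duistermaat--Heckman theorem \cite{Duistermaat-Heckman}, and our use of envelopes follows R.~Berman \cite{Berman}.

\subsubsection*{Organization of the paper}
Section \ref{sec-geometry} collects the facts we need about $X$, its flag manifold and its Busemann functions. In Section \ref{sec-contact} we set up a duality between plurisubharmonic functions on $X$ and on the flag manifold, and we prove Theorem \ref{thm-mass}. Theorem \ref{thm-main} is deduced in Section \ref{sec-proof}, along the lines of \cite{Brendle,Han-Xu}. Two auxiliary results are postponed: the regularity of envelopes is in Appendix \ref{app-envelope}, and a lemma on convex subsets of $\R^4$ is in Appendix \ref{app-convex}.

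\section{The geometry of symmetric spaces of complex type}\label{sec-geometry}

\subsection{The geometric framework}

The structure theory used in this part can be found in \cite{Helgason,Knapp}.

\subsubsection*{The space $X$}
Write $\fg=\fk\oplus\fp$ for the Lie algebra of $G$, where $\fp=i\fk$. We identify $\fp$ with $T_oX$, so that the geodesics through $o$ are the curves $t\mapsto e^{tY}o$ with $Y\in\fp$. The space $X$ is a Cartan--Hadamard manifold. The inner product of $\fp$ extends to a complex bilinear form $\langle\cdot,\cdot\rangle$ on $\fg$, which is invariant under $\Ad(G)$. Let $Z\mapsto Z^*$ be the antilinear involution of $\fg$ which fixes $\fp$.

For $\xi,Y,Y'\in\fp$, set
\begin{equation}\label{eqn-R}
R_\xi(Y,Y')=\langle\xi,[Y,Y']\rangle .
\end{equation}
This number is purely imaginary, because $[\fp,\fp]\subset i\fp$. Every tangent space of $X$ is identified with $\fp$ up to the action of $K$, so $R_\xi$ is defined for all $\xi\in TX$.

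\subsubsection*{Roots}
Fix a maximal abelian subspace $\fa\subset\fp$ and an open Weyl chamber $\fa^+\subset\fa$. In all sums and products, $\alpha$ runs over the positive roots, and $q$ denotes their number. Choose $E_\alpha$ in the root space $\fg_{-\alpha}$ with $\langle E_\alpha,E_\alpha^*\rangle=1$. Then $\langle\lambda,[E_\alpha^*,E_\alpha]\rangle=\alpha(\lambda)$ for $\lambda\in\fa$. Every $Y\in\fp$ can be written
$$
Y=Y_0+\sum\bigl(Y_\alpha E_\alpha+\overline{Y_\alpha}E_\alpha^*\bigr),\qquad |Y|^2=|Y_0|^2+2\sum|Y_\alpha|^2,
$$
with $Y_0\in\fa$ and $Y_\alpha\in\C$. For $\lambda\in\fa$ we define the real symmetric form
$$
\beta_\lambda(Y,Y')=\sum\alpha(\lambda)\bigl(\overline{Y_\alpha}Y'_\alpha+Y_\alpha\overline{Y'_\alpha}\bigr).
$$
The form $R_\lambda$ is given by the same sum with a minus sign between the two terms. Hence
\begin{equation}\label{eqn-beta+R}
(\beta_\lambda+R_\lambda)(Y,Y')=2\sum\alpha(\lambda)\overline{Y_\alpha}Y'_\alpha .
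\end{equation}
The vectors of $\Ad(K)\fa^+$ are called \emph{regular}. The other vectors of $\fp$ form the zero set of a nonzero polynomial.

\subsubsection*{The flag manifold}
Let $U=\exp(\bigoplus\fg_\alpha)$, and let $B=\exp(\fa\oplus i\fa)\,U$ be the Borel subgroup. The flag manifold $\cF=G/B$ is a compact connected complex manifold of dimension $q$, on which $K$ acts transitively. Consequently $G$ acts transitively on $X\times\cF$. Near the point $B$ we use the holomorphic coordinates
$$
z\in\C^q\longmapsto e^{\zeta}B,\qquad\zeta=\sum z_\alpha E_\alpha .
$$
We write $dd^c=i\partial\bar\partial$ and $\vol(\omega)=\omega^q/q!$. If $X$ is Euclidean, then $\cF$ is a point and volume forms on it are equal to $1$.

\subsection{Busemann functions}

For $\lambda\in\fa$, the Iwasawa decomposition $G=K\exp(\fa)U$ defines a smooth function
$$
\Lambda_\lambda(ke^a\mathsf{n})=\langle\lambda,a\rangle\qquad(k\in K,\ a\in\fa,\ \mathsf{n}\in U).
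$$
It is linear in $\lambda$ and satisfies $\Lambda_\lambda(kgb)=\Lambda_\lambda(g)+\Lambda_\lambda(b)$ for $k\in K$ and $b\in B$. Its restriction to $B$ is pluriharmonic.

\begin{lemma}\label{lem-expansion}
The differential of $\Lambda_\lambda$ at the identity is $Z\mapsto\Real\langle\lambda,Z\rangle$. For $Y\in\fp$ and $z\in\C^q$,
$$
\Lambda_\lambda(e^{-Y}e^\zeta)=-\langle\lambda,Y\rangle+\sum\alpha(\lambda)\Bigl(\tfrac12|z_\alpha|^2+|Y_\alpha|^2-2\Real(\overline{z_\alpha}Y_\alpha)\Bigr)+O(|Y|^3+|z|^3).
$$
\end{lemma}
\begin{proof}
Both statements are linear in $\lambda$, and highest weights span $\fa$. So we may assume that $\lambda$ is the highest weight of an irreducible unitary representation of $K$, which we extend holomorphically to $G$. If $v$ is a unit highest weight vector, then $\Lambda_\lambda(g)=\log\|gv\|$. This gives the first statement.

Let $\eta=\sum Y_\alpha E_\alpha$, so that $Yv=\langle\lambda,Y\rangle v+\eta v$. The vectors $\eta v$, $\zeta v$ and $\zeta^2v$ are orthogonal to $v$. The vectors $E_\alpha v$ are mutually orthogonal, and $\|E_\alpha v\|^2=\alpha(\lambda)$. Since $Y$ acts by a Hermitian operator, we get, up to terms of order three,
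$$
\|e^{-Y}e^\zeta v\|^2=1-2\langle\lambda,Y\rangle+2\langle\lambda,Y\rangle^2+\|\zeta v\|^2+2\|\eta v\|^2-4\Real(\zeta v\,|\,\eta v).
$$
Take half the logarithm.
\end{proof}

For $\lambda\in\fa^+$, $p=go\in X$ and $\theta=sB\in\cF$, the \emph{Busemann function} is
$$
c_\lambda(p,\theta)=\Lambda_\lambda(g^{-1}s)-\Lambda_\lambda(s).
$$
It does not depend on the choice of $g$ and $s$, and for $h\in G$ we have
\begin{equation}\label{eqn-cocycle}
c_\lambda(hp,h\theta)=c_\lambda(p,\theta)+c_\lambda(ho,h\theta).
\end{equation}
Next, let $s(\cdot)$ be a local holomorphic section of $G\to\cF$, and set
$$
\omega_{\lambda,p}=dd^c\,\Lambda_\lambda(g^{-1}s(\cdot)),\qquad\omega_\lambda=\omega_{\lambda,o}.
$$
These forms do not depend on the section, because $\Lambda_\lambda$ is pluriharmonic on $B$. They are therefore defined on all of $\cF$, and $h^*\omega_{\lambda,hp}=\omega_{\lambda,p}$. Finally, let
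$$
\pi_p(\lambda,\theta)=-\nabla_p\,c_\lambda(p,\theta)\in T_pX,\qquad J(\lambda)=\prod2\alpha(\lambda).
$$

\begin{proposition}\label{prop-Busemann}
Let $p\in X$, $\lambda\in\fa^+$ and $\theta\in\cF$.
\begin{enumerate}
\item The form $\omega_{\lambda,p}$ is K\"ahler, and $\omega_\lambda$ is $K$-invariant.
\item The function $c_\lambda(\cdot,\theta)$ is convex, and its gradient has norm $|\lambda|$. When $\theta=B$, its gradient at $o$ is $-\lambda$ and its Hessian at $o$ is $\beta_\lambda$.
\item The map $\pi_p$ is a diffeomorphism from $\fa^+\times\cF$ onto the set of regular vectors of $T_pX$. It pulls Lebesgue measure back to $J(\lambda)\,d\lambda\,\vol(\omega_{\lambda,p})$.
\item For $p'\neq p$, the function $(\lambda,\theta)\mapsto c_\lambda(p',\theta)-c_\lambda(p,\theta)$ has no critical point in $\fa^+\times\cF$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{eqn-cocycle} and transitivity, each local statement may be checked at $(p,\theta)=(o,B)$. At this point, Lemma \ref{lem-expansion} gives $\omega_\lambda=\frac i2\sum\alpha(\lambda)\,dz_\alpha\wedge d\overline{z_\alpha}$, as well as the gradient and Hessian stated in (2). This proves (1) and (2).

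We have $\pi_o(\lambda,kB)=\Ad(k)\lambda$ for $k\in K$, so $\pi_o$ is the usual polar coordinate diffeomorphism. By Lemma \ref{lem-expansion}, the vector $\xi=\pi_o(\lambda,e^\zeta B)$ satisfies $\xi_0=\lambda+O(|z|^2)$ and $\xi_\alpha=\alpha(\lambda)z_\alpha+O(|z|^2)$. The pull-back of Lebesgue measure at $z=0$ is thus $d\lambda\prod(2\alpha(\lambda)^2\,dz_\alpha)$, where $dz_\alpha$ is Lebesgue measure on $\C$. This is (3).

For (4), suppose that $(\lambda,B)$ is critical, that $p=o$, and that $p'=\mathsf{n}e^ao$ with $\mathsf{n}\in U$ and $a\in\fa$. Since $c_\lambda(o,\cdot)=0$ and $c_\lambda(p',B)=-\langle\lambda,a\rangle$, differentiating in $\lambda$ gives $a=0$. Then
$$
c_\lambda(p',e^\zeta B)=\Lambda_\lambda\bigl(e^{\Ad(\mathsf{n}^{-1})\zeta}\bigr)-\Lambda_\lambda(e^\zeta),
$$
and differentiating in $\zeta$ gives $\Real\langle\Ad(\mathsf{n})\lambda-\lambda,\zeta\rangle=0$ for all $\zeta\in\bigoplus\fg_{-\alpha}$. The vector $\Ad(\mathsf{n})\lambda-\lambda$ lies in $\bigoplus\fg_\alpha$, so it vanishes. As $\lambda$ is regular, $\mathsf{n}$ is the identity. Hence $p'=p$.
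\end{proof}

\subsection{Plurisubharmonic functions on $X$}

\begin{definition}
We denote by $\cP(X)$ the set of continuous functions $\Psi$ on $X$ whose lift $g\mapsto\Psi(go)$ is plurisubharmonic on $G$.
\end{definition}

The set $\cP(X)$ is a convex cone. Its elements are geodesically convex (compare \cite{Azad-Loeb}). Indeed, for $Y\in\fp$, the subharmonic function $\tau\mapsto\Psi(ge^{\tau Y}o)$ on $\C$ depends only on $\Real\tau$. We write $\xi\in\partial\Psi(p)$ when $\Psi(\exp_pY)\ge\Psi(p)+\langle\xi,Y\rangle$ for all $Y\in T_pX$.

\begin{lemma}\label{lem-approx}
Every $\Psi\in\cP(X)$ is the decreasing limit, as $\varepsilon\downarrow0$, of smooth functions $\Psi_\varepsilon$ on $X$ such that $\Psi_\varepsilon(p)/d(o,p)\to+\infty$ at infinity and the Hermitian matrix $\nabla^2\Psi_\varepsilon-R_{\nabla\Psi_\varepsilon}$ is everywhere positive definite.
\end{lemma}
\begin{proof}
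We first compute the Levi form of the lift of a smooth function $W$ on $X$. Let $Z=Y+iY'$ with $Y,Y'\in\fp$. Since $iY'\in\fk$, the Campbell--Hausdorff formula gives
$$
e^{tZ}o=\exp\bigl(tY-\tfrac i2t^2[Y,Y']+O(t^3)\bigr)o\qquad(t\in\R).
$$
The second derivative of $t\mapsto W(ge^{tZ}o)$ at $0$ is therefore $\nabla^2W(Y,Y)-iR_{\nabla W}(Y,Y')$. Add the same quantity for $iZ$. We find that the Laplacian at $0$ of the function $\tau\mapsto W(ge^{\tau Z}o)$ on $\C$ is
$$
\nabla^2W(Y,Y)+\nabla^2W(Y',Y')-2iR_{\nabla W}(Y,Y')=(\nabla^2W-R_{\nabla W})(Y-iY',Y+iY').
$$
So the positivity we require is strict plurisubharmonicity of the lift.

Choose a faithful holomorphic representation $\varrho:G\to SL_N(\C)$ which is unitary on $K$, and set $\sigma(go)=\tr(\varrho(g)\varrho(g)^*)$. The lift of $\sigma$ is strictly plurisubharmonic, and $\sigma(e^Yo)\ge e^{\delta|Y|}$ for some $\delta>0$. Let $\chi$ be a smooth compactly supported probability density on $\fg$ which is invariant under $Z\mapsto e^{it}Z$. Define
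$$
\Psi_\varepsilon(p)=\int_\fg\Psi(e^{\varepsilon Z}p)\,\chi(Z)\,dZ+\varepsilon\sigma(p).
$$
For small $\varepsilon$, the integral is a convolution on $G$ with a smooth compactly supported function. It is therefore smooth, and it belongs to $\cP(X)$. It decreases to $\Psi$ as $\varepsilon\downarrow0$, by monotonicity of the circle means of the subharmonic functions $\tau\mapsto\Psi(e^{\tau Z}p)$. Finally, the convex function $\Psi$ is bounded below by $-C(1+d(o,\cdot))$, which gives the growth condition.
\end{proof}

\section{The contact set}\label{sec-contact}

In this section, $\iota:\Sigma\to X$ is an immersion of an $n$-manifold and $u\in C^2(\Sigma)$. We omit $\iota$ when no confusion can arise.

\subsection{Critical points and critical values}

Let $\cN\subset T^\perp\Sigma$ be the open set of pairs $(x,y)$ such that $x\notin\dS$ and $\xi=\nabla u(x)+y$ is regular. Define the $C^1$ map
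$$
\Xi:\cN\to\fa^+\times\cF,\qquad\Xi(x,y)=\pi_x^{-1}(\xi).
$$
The preimages of $(\lambda,\theta)$ under $\Xi$ correspond exactly to the interior critical points of $u+c_\lambda(\cdot,\theta)$ on $\Sigma$. At such a point, the Hessian of this function is
$$
S(x,y)=\nabla^2u-\langle\II,y\rangle+\nabla^2c_\lambda(\cdot,\theta)|_{T_x\Sigma},
$$
where the last Hessian is taken in $X$.

\begin{lemma}\label{lem-area}
The critical points of $\Xi$ are the zeros of $\det S$. For every Borel function $\phi\ge0$ on $\cN$,
$$
\int_\cN\phi\,|\det S|\,dy\,dx=\int_{\fa^+}J(\lambda)\Bigl(\int_\cF\ \sum_{(x,y)\in\Xi^{-1}(\lambda,\theta)}\phi(x,y)\,\vol(\omega_{\lambda,x})(\theta)\Bigr)d\lambda .
$$
\end{lemma}
\begin{proof}
Use the normal connection to write a tangent vector to $T^\perp\Sigma$ as $(v,\dot y)\in T_x\Sigma\oplus T_x^\perp\Sigma$. Differentiate the identity $\pi_x(\Xi(x,y))=\nabla u(x)+y$ covariantly. The vector $d\pi_x\circ d\Xi(v,\dot y)$ has tangential component $Sv$. Its normal component is $\dot y$ plus a linear function of $v$. Thus $d\pi_x\circ d\Xi$ has determinant $\det S$. We conclude by Proposition \ref{prop-Busemann}(3) and the area formula.
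\end{proof}

Suppose that $S(x,y)>0$, and let $(\lambda,\theta)=\Xi(x,y)$. By the implicit function theorem, for $\theta'$ near $\theta$ the function $u+c_\lambda(\cdot,\theta')$ has a unique critical point $x(\theta')$ near $x$, which depends on $\theta'$ in a $C^1$ way. We call its critical value $\varphi(\theta')$ the \emph{branch} through $x$. The differential of $\varphi$ at $\theta'$ is that of $c_\lambda(x(\theta'),\cdot)$, so $\varphi$ is of class $C^2$. The next lemma contains the cancellation on which the paper rests.

\begin{lemma}\label{lem-branch}
Let $(x,y)\in\cN$ and $(\lambda,\theta)=\Xi(x,y)$. Then $S\ge Q$ as Hermitian matrices. Assume moreover that $S>0$, and let $\varphi$ be the branch through $x$. Then, at the point $\theta$,
\begin{enumerate}
\item $\omega_\lambda+dd^c\varphi\ge0$ if and only if $Q\ge0$;
\item $\displaystyle\vol(\omega_\lambda+dd^c\varphi)=\frac{\det Q}{\det S}\,\vol(\omega_{\lambda,x})$.
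\end{enumerate}
\end{lemma}
\begin{proof}
Let $s(\cdot)$ be a local holomorphic section of $G\to\cF$. The form $\omega_\lambda+dd^c\varphi$ is $dd^c$ of the critical value of
\begin{equation}\label{eqn-potential}
x'\longmapsto u(x')+\Lambda_\lambda(g^{-1}s(\theta')),\qquad\mbox{where }\iota(x')=go .
\end{equation}
This expression is unchanged when $g$ and $s$ are multiplied on the left by the same element of $G$. So we may assume that $\iota(x)=o$, $\theta=B$ and $s=e^\zeta$. Then $\xi=\lambda$.

Let $e_1,\dots,e_n$ be an orthonormal basis of $T_x\Sigma\subset\fp$, and let $L$ be the $q\times n$ complex matrix with entries $L_{\alpha j}=\sqrt{2\alpha(\lambda)}\,(e_j)_\alpha$. By \eqref{eqn-beta+R} and Proposition \ref{prop-Busemann}(2),
\begin{equation}\label{eqn-S-Q}
S-Q=(\beta_\lambda+R_\lambda)|_{T_x\Sigma}=L^*L\ge0 .
\end{equation}

Now assume $S>0$. Use normal coordinates $v\in\R^n$ on $\Sigma$ and the coordinates $w_\alpha=\sqrt{2\alpha(\lambda)}\,z_\alpha$ on $\cF$. By Lemma \ref{lem-expansion}, the function \eqref{eqn-potential} equals
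$$
u(x)+\tfrac12v^{T}Sv-\Real(w^*Lv)+\tfrac14|w|^2+o(|v|^2+|w|^2).
$$
Put $\gamma=L^*w$. The quadratic part is minimal in $v$ at $v=S^{-1}\Real\gamma$, where its value is
$$
\tfrac14|w|^2-\tfrac12(\Real\gamma)^TS^{-1}\Real\gamma=\tfrac14w^*(I-LS^{-1}L^*)w-\tfrac14\Real(\gamma^TS^{-1}\gamma).
$$
The last term is pluriharmonic in $w$, and $\omega_{\lambda,x}=dd^c(\frac14|w|^2)$ at $w=0$. Hence the matrix of $\omega_\lambda+dd^c\varphi$ relative to $\omega_{\lambda,x}$ is $I-LS^{-1}L^*$. By \eqref{eqn-S-Q}, this matrix and $Q$ are the two Schur complements of
$$
\begin{pmatrix}S&L^*\\L&I\end{pmatrix}.
$$
So one is nonnegative exactly when the other is, and $\det S\,\det(I-LS^{-1}L^*)=\det Q$.
\end{proof}

\subsection{Duality}

Recall that a function $\phi:\cF\to[-\infty,+\infty)$, not identically $-\infty$, is \emph{$\omega_\lambda$-plurisubharmonic} if its sum with any local potential of $\omega_\lambda$ is plurisubharmonic. The second part of the next proposition is a non-commutative analogue of Kiselman's minimum principle \cite{Kiselman}.

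\begin{proposition}\label{prop-duality}
Let $\lambda\in\fa^+$.
\begin{enumerate}
\item If $\phi$ is continuous and $\omega_\lambda$-plurisubharmonic, then the function
$$
p\longmapsto\max_{\theta\in\cF}\bigl(\phi(\theta)-c_\lambda(p,\theta)\bigr)
$$
belongs to $\cP(X)$.
\item If $\Psi\in\cP(X)$, then the function
$$
\Psi^*(\theta)=\inf_{p\in X}\bigl(\Psi(p)+c_\lambda(p,\theta)\bigr)
$$
is either $\omega_\lambda$-plurisubharmonic or identically $-\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The function $\hat\phi(s)=\phi(sB)+\Lambda_\lambda(s)$ is plurisubharmonic on $G$. Indeed, in a local trivialization $s=s(\theta)b$ of $G\to\cF$, it is the sum of a plurisubharmonic function of $\theta$ and a pluriharmonic function of $b$. Given $p=go$, every $\theta$ can be written $gkB$ with $k\in K$, and then $c_\lambda(p,\theta)=-\Lambda_\lambda(gk)$. The lift of the function in (1) is thus $g\mapsto\max_{k\in K}\hat\phi(gk)$. This is a continuous supremum of plurisubharmonic functions.

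(2) Let $\Psi_\varepsilon$ be given by Lemma \ref{lem-approx}. For each $\theta$, the function $\Psi_\varepsilon+c_\lambda(\cdot,\theta)$ tends to $+\infty$ at infinity and has a positive definite Hessian. So it has a single critical point, which is its minimum. Therefore $\Psi_\varepsilon^*$ is locally a branch, for $\Sigma=X$ and $u=\Psi_\varepsilon$. In this case $Q=\nabla^2\Psi_\varepsilon-R_{\nabla\Psi_\varepsilon}>0$. By Lemma \ref{lem-branch}(1), $\Psi_\varepsilon^*$ is $\omega_\lambda$-plurisubharmonic. These functions decrease to $\Psi^*$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm-mass}}

From now on, $\Sigma$ is compact and $\partial_\nu u\ge1$ on $\dS$.

\subsubsection*{Definition of $\cC$}
For $\lambda\in\fa^+$, define two functions on $\cF$:
\begin{align*}
\Phi_\lambda(\theta)&=\min_{x\in\Sigma}\bigl(u(x)+c_\lambda(x,\theta)\bigr),\\
P_\lambda(\theta)&=\sup\{\phi(\theta)\ |\ \phi\mbox{ is $\omega_\lambda$-plurisubharmonic and }\phi\le\Phi_\lambda\}.
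\end{align*}
By Proposition \ref{prop-envelope}, the envelope $P_\lambda$ is $\omega_\lambda$-plurisubharmonic and of class $C^{1,1}$. Since $\omega_\lambda$ and $c_\lambda$ are linear in $\lambda$, the function $\lambda\mapsto P_\lambda(\theta)$ is concave, hence continuous on $\fa^+$. Being separately continuous, $(\lambda,\theta)\mapsto P_\lambda(\theta)$ is Borel.

To deal with multiple points of the immersion, we choose a Borel set $\Sigma_0\subset\Sigma$ which meets each nonempty fibre of the map $j=(\iota,u):\Sigma\to X\times\R$ in exactly one point. For instance, cover $\Sigma$ by compact sets $D_1,\dots,D_l$ on which $\iota$ is injective, and take the union of the sets $D_i\setminus j^{-1}(j(D_1\cup\dots\cup D_{i-1}))$.

\begin{definition}
The \emph{contact set} $\cC$ consists of the pairs $(x,y)\in\cN$ such that $x\in\Sigma_0$, $Q(x,y)\ge0$ and
\begin{equation}\label{eqn-contact}
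u(x)+c_\lambda(x,\theta)=P_\lambda(\theta),\qquad\mbox{where }(\lambda,\theta)=\Xi(x,y).
\end{equation}
\end{definition}

This set is Borel and satisfies item (1) of Theorem \ref{thm-mass}. Condition \eqref{eqn-contact} says that $x$ minimizes $u+c_\lambda(\cdot,\theta)$ and that $P_\lambda(\theta)=\Phi_\lambda(\theta)$.

\subsubsection*{Convexity of the fibres}
Say that $\xi\in T_{\iota(x)}X$ \emph{supports} $u$ at $x$ if there is $\Psi\in\cP(X)$ with
$$
\Psi\circ\iota\le u,\qquad\Psi(\iota(x))=u(x),\qquad\xi\in\partial\Psi(\iota(x)).
$$
The vectors which support $u$ at $x$ form a convex set, because $\cP(X)$ is convex.

\begin{lemma}\label{lem-support}
A pair $(x,y)\in\cN$ satisfies \eqref{eqn-contact} if and only if $\xi=\nabla u(x)+y$ supports $u$ at $x$.
\end{lemma}
\begin{proof}
Assume \eqref{eqn-contact}, and let $\Psi(p)=\max_{\theta'}(P_\lambda(\theta')-c_\lambda(p,\theta'))$. By Proposition \ref{prop-duality}(1), $\Psi\in\cP(X)$. Since $P_\lambda\le\Phi_\lambda$, we have $\Psi\le u$ on $\Sigma$. Moreover $\Psi\ge P_\lambda(\theta)-c_\lambda(\cdot,\theta)$ on $X$. At $x$, this smooth minorant has value $u(x)$ and gradient $\xi$. As $\Psi$ is convex, $\xi\in\partial\Psi(x)$.

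Conversely, assume that $\xi$ supports $u$ at $x$, by means of a function $\Psi$. The convex function $c_\lambda(\cdot,\theta)$ has gradient $-\xi$ at $x$. So $\Psi+c_\lambda(\cdot,\theta)$ attains its minimum over $X$ at $x$, that is, $\Psi^*(\theta)=u(x)+c_\lambda(x,\theta)$. By Proposition \ref{prop-duality}(2), $\Psi^*$ is $\omega_\lambda$-plurisubharmonic. Also $\Psi^*\le\Phi_\lambda$, because $\Psi\le u$ on $\Sigma$. Hence
$$
u(x)+c_\lambda(x,\theta)=\Psi^*(\theta)\le P_\lambda(\theta)\le\Phi_\lambda(\theta)\le u(x)+c_\lambda(x,\theta).\qedhere
$$
\end{proof}

The fibre of $\cC$ over $x$ is empty unless $x\in\Sigma_0\setminus\dS$ and the affine space $\nabla u(x)+T_x^\perp\Sigma$ contains a regular vector. In that case, the non-regular vectors of this affine space form a null set. By Lemma \ref{lem-support}, the fibre then agrees almost everywhere with
$$
\{y\in T_x^\perp\Sigma\ |\ Q(x,y)\ge0\mbox{ and }\nabla u(x)+y\mbox{ supports }u\mbox{ at }x\}.
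$$
This set is convex, since $Q$ is affine in $y$. Item (2) is proved.

\subsubsection*{The mass identity}
On $\cC$ we have $0\le Q\le S$, so $\det Q$ vanishes wherever $\det S$ does. By Lemma \ref{lem-area},
\begin{equation}\label{eqn-mass-1}
\int_\cC\psi(\xi)\det Q\,dy\,dx=\int_{\fa^+}\psi(\lambda)J(\lambda)\Bigl(\int_\cF\mu_\lambda\Bigr)d\lambda,
\end{equation}
where
$$
\mu_\lambda(\theta)=\sum\frac{\det Q(x,y)}{\det S(x,y)}\,\vol(\omega_{\lambda,x})(\theta)
$$
and the sum runs over the pairs $(x,y)\in\cC\cap\Xi^{-1}(\lambda,\theta)$ with $S>0$. We claim that for almost every $\lambda\in\fa^+$ with $|\lambda|<1$,
\begin{equation}\label{eqn-mass-2}
\mu_\lambda=\vol(\omega_\lambda+dd^cP_\lambda)\quad\mbox{almost everywhere on }\cF.
\end{equation}

Call $(\lambda,\theta)$ \emph{good} if it is a regular value of $\Xi$ and a point of differentiability of the locally Lipschitz function $(\lambda,\theta)\mapsto\Phi_\lambda(\theta)$. By the theorems of Sard and Rademacher, almost every pair is good. Fix $\lambda$ with $|\lambda|<1$ such that $(\lambda,\theta)$ is good for almost every $\theta$.

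Let $(\lambda,\theta)$ be good, and consider the minimizers of $u+c_\lambda(\cdot,\theta)$ on $\Sigma$. On $\dS$, the outward derivative of this function is at least $1-|\lambda|>0$, so they are interior points. They satisfy $S>0$, because $(\lambda,\theta)$ is a regular value. For each minimizer $x$, the function $(\lambda',\theta')\mapsto u(x)+c_{\lambda'}(x,\theta')$ touches $\Phi$ from above at $(\lambda,\theta)$, so all these functions have the same differential there. By Proposition \ref{prop-Busemann}(4), all minimizers have the same image in $X$, and hence the same value of $u$. They therefore form a fibre of $j$, and exactly one of them, say $x_\theta$, lies in $\Sigma_0$.

On the set $\{P_\lambda<\Phi_\lambda\}$, the sum defining $\mu_\lambda$ is empty. The right-hand side of \eqref{eqn-mass-2} vanishes almost everywhere on this set, by Proposition \ref{prop-envelope}.

Now consider the set $\{P_\lambda=\Phi_\lambda\}$. The pairs $(x,\theta)$ for which $x$ is an interior critical point of $u+c_\lambda(\cdot,\theta)$ with $S>0$ form a manifold. It is covered by countably many local graphs over $\cF$; let $\varphi_1,\varphi_2,\dots$ be the corresponding branches. The functions $P_\lambda$ and $\varphi_i$ are locally $C^{1,1}$, so their second derivatives agree almost everywhere on $\{P_\lambda=\varphi_i\}$. Hence, for almost every $\theta$ with $P_\lambda(\theta)=\Phi_\lambda(\theta)$, the branch $\varphi$ through $x_\theta$ satisfies
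$$
\omega_\lambda+dd^c\varphi=\omega_\lambda+dd^cP_\lambda\ge0\quad\mbox{at }\theta .
$$
By Lemma \ref{lem-branch}(1), $Q\ge0$ at the corresponding point of $\cN$, which therefore belongs to $\cC$. It is the only point in the sum defining $\mu_\lambda(\theta)$. Lemma \ref{lem-branch}(2) now gives \eqref{eqn-mass-2}.

By \eqref{eqn-mass-2} and Proposition \ref{prop-envelope}, we get $\int_\cF\mu_\lambda=\int_\cF\vol(\omega_\lambda)$. Insert this in \eqref{eqn-mass-1}. By Proposition \ref{prop-Busemann}(3), the right-hand side becomes $\int_\fp\psi(\xi)\,d\xi$. This completes the proof of Theorem \ref{thm-mass}.\qed

\section{The Michael--Simon inequality}\label{sec-proof}

We prove Theorem \ref{thm-main}. The product of $X$ with a Euclidean space is again of complex type, so we may assume that $m=4$. We may also assume that $\Sigma$ is connected. Indeed, $t\mapsto t^{(n-1)/n}$ is strictly subadditive, so the inequality for the components implies the strict inequality for a disconnected $\Sigma$.

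\subsection{Proof of the inequality}

\subsubsection*{The Neumann problem}
The left-hand side of \eqref{eqn-MS} is positive, because a Cartan--Hadamard manifold contains no closed minimal submanifold. After multiplying $f$ by a constant, we may assume that
$$
\int_\Sigma\sqrt{|\nabla f|^2+f^2|H|^2}+\int_{\dS}f=n\int_\Sigma\fn .
$$
We then have to prove that $\int_\Sigma\fn\ge\kappa_n$. As in \cite{Brendle}, this normalization allows us to solve
$$
\dv(f\nabla u)=n\fn-\sqrt{|\nabla f|^2+f^2|H|^2}\ \mbox{ in }\Sigma,\qquad\partial_\nu u=1\ \mbox{ on }\dS .
$$
The right-hand side of the equation is Lipschitz, so $u\in C^2(\Sigma)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eqn-trace}
f\tr Q=f\Delta u-f\langle H,y\rangle\le n\fn-(1-|\xi|)\sqrt{|\nabla f|^2+f^2|H|^2}.
\end{equation}
Let $\cC$ be given by Theorem \ref{thm-mass}. On the set $\{|\xi|<1\}\subset T^\perp\Sigma$, define
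$$
h=f^{-\frac{n}{n-1}}\det Q\ \mbox{ on }\cC,\qquad h=0\ \mbox{ elsewhere}.
$$
By \eqref{eqn-trace} and the arithmetic-geometric mean inequality, $0\le h\le1$. The function $\det^{1/n}$ is concave on nonnegative Hermitian matrices, and $Q$ is affine in $y$. So, for every $x$ and every $\tau>0$, the set $\{y\ |\ h(x,y)>\tau\}$ agrees almost everywhere with a closed convex subset of $T_x^\perp\Sigma\simeq\R^4$.

\subsubsection*{Integration over the normal spaces}
Let $r(x)=|\nabla u(x)|^2$. For $0<s<1-r(x)$, let $d_x(s)$ be $s$ times the average of $1-h(x,\cdot)$ over the sphere $\{|y|^2=s\}$. Set $d_x(s)=0$ for $s\le0$.

Write $1-h=\int_0^1\mathbf{1}_{\{h\le\tau\}}\,d\tau$ and apply Lemma \ref{lem-convex} for each $\tau$. It shows that $s^{-1/4}d_x(s)$ agrees almost everywhere on $(0,1-r(x))$ with a nondecreasing function. Since $s^{1/4}e^{-s/4}$ increases on $(0,1)$, the same holds for $e^{-s/4}d_x(s)$ on $(-\infty,1-r(x))$. Consequently, the nonnegative function
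$$
D(t)=\int_\Sigma\fn(x)\,d_x(t-r(x))\,dx\qquad(0<t<1)
$$
satisfies $D'\ge D/4$ in the sense of distributions.

Let $\phi\ge0$ be a Borel function on $[0,+\infty)$ which vanishes on $[1,+\infty)$. Polar coordinates give
\begin{align*}
\int_{T_x^\perp\Sigma}\phi(|\xi|^2)\,h\,dy&=\pi^2\int_0^1\phi(t)\bigl((t-r(x))_+-d_x(t-r(x))\bigr)dt,\\
\int_{\R^{n+4}}\phi(|\xi|^2)\,d\xi&=\pi^2\int_0^1\phi(t)\,\frac{2\kappa_n}{n+2}\,t^{\frac n2+1}\,dt .
\end{align*}
Theorem \ref{thm-mass}(3), applied with $\psi(\xi)=\phi(|\xi|^2)$ for all such $\phi$, therefore shows that
$$
D(t)=\int_\Sigma\fn\,(t-r)_+-\frac{2\kappa_n}{n+2}\,t^{\frac n2+1}
$$
for almost every $t\in(0,1)$. We identify $D$ with this Lipschitz function on $[0,1]$. The inequality $D'\ge D/4$ then reads
$$
\int_{\{r<t\}}\fn-\kappa_nt^{\frac n2}\ge\frac14D(t)
$$
for almost every $t$. Letting $t$ tend to $1$, we obtain
\begin{equation}\label{eqn-final}
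\int_{\{|\nabla u|<1\}}\fn\ \ge\ \kappa_n+\frac14D(1)\ \ge\ \kappa_n .
\end{equation}
This proves \eqref{eqn-MS}.

\subsection{Optimality and the equality case}

Take $f=1$, and let $\Sigma$ be the image under $\exp_o$ of the ball of radius $\varepsilon$ in an $n$-dimensional subspace of $T_oX$. Both sides of \eqref{eqn-MS} are equivalent to $n\kappa_n\varepsilon^{n-1}$ as $\varepsilon\to0$, so the constant is optimal. A round ball in a flat totally geodesic subspace, with $f$ constant, gives equality.

Conversely, assume that equality holds, so that $\int_\Sigma\fn=\kappa_n$. By \eqref{eqn-final}, the open set $\{|\nabla u|<1\}$ is dense in $\Sigma$ and $D(1)=0$. As $D$ is nonnegative and nondecreasing, it vanishes identically. Hence $h=1$ almost everywhere on $\{|\xi|<1\}$. Together with \eqref{eqn-trace}, this forces
$$
Q=f^{\frac1{n-1}}I\qquad\mbox{and}\qquad\nabla f=0
$$
almost everywhere on that set, and then everywhere on it by continuity. Take real parts, let $y$ vary, and use the density of $\{|\nabla u|<1\}$. We find that $f$ is constant, that $\II=0$, and that $\nabla^2u$ is $\gamma$ times the metric of $\Sigma$, where $\gamma=f^{1/(n-1)}$. In particular $|\Sigma|=\kappa_n\gamma^{-n}$.

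Let $x_0$ be a minimum point of $u$; it is not on $\dS$. Along a unit speed geodesic of $\Sigma$ issued from $x_0$, we have $|\nabla u|=\gamma t$ at time $t$. Since $|\nabla u|\ge1$ on $\dS$, these geodesics are defined up to time $1/\gamma$. The immersion is totally geodesic, so $\iota\circ\exp^\Sigma_{x_0}=\exp^X_{\iota(x_0)}\circ\,d\iota$. The exponential map of $X$ is injective, and its differential does not decrease lengths. Thus $\exp^\Sigma_{x_0}$ embeds the closed ball of radius $1/\gamma$ onto a subset of $\Sigma$ of volume at least $\kappa_n\gamma^{-n}=|\Sigma|$. It follows that this map is onto and is an isometry.

So $\Sigma$ is an embedded, totally geodesic, Euclidean ball. The sectional curvatures of $X$ vanish on its tangent space, which is therefore an abelian subspace of $\fp$. Hence $\Sigma$ lies in a flat totally geodesic subspace. This completes the proof of Theorem \ref{thm-main}.\qed

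\appendix

\section{Envelopes on the flag manifold}\label{app-envelope}

We use the following results of E.~Bedford and B.A.~Taylor \cite{Bedford-Taylor-1,Bedford-Taylor-2}; see also \cite{Guedj-Zeriahi}.
\begin{enumerate}
\item[(a)] For a continuous plurisubharmonic function $w$ on an open subset of $\C^q$, the product $(dd^cw)^q$ is a well-defined positive measure. If $w$ is $C^{1,1}$, it is given by the pointwise product, which exists almost everywhere.
\item[(b)] If $w$ is continuous and $\omega$-plurisubharmonic on a compact K\"ahler manifold $(M,\omega)$ of dimension $q$, then $\int_M(\omega+dd^cw)^q=\int_M\omega^q$.
\item[(c)] If $w$ is continuous and plurisubharmonic near a closed ball of $\C^q$, there is a continuous plurisubharmonic function $\tilde w\ge w$ which equals $w$ outside the open ball and satisfies $(dd^c\tilde w)^q=0$ inside it.
\end{enumerate}
For smooth obstacles, statements such as the next one are well known \cite{Berman}. Our obstacle is only semiconcave, so we include a proof. It is the Bedford--Taylor argument by automorphisms.

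\begin{proposition}\label{prop-envelope}
Let $\omega$ be a $K$-invariant K\"ahler form on $\cF$. Let $\Phi$ be the pointwise minimum of a family of functions which is bounded in $C^2(\cF)$. Let $P$ be the supremum of the $\omega$-plurisubharmonic functions $\phi\le\Phi$. Then:
\begin{enumerate}
\item $P$ is $\omega$-plurisubharmonic and of class $C^{1,1}$;
\item $\vol(\omega+dd^cP)=0$ almost everywhere on $\{P<\Phi\}$;
\item $\int_\cF\vol(\omega+dd^cP)=\int_\cF\vol(\omega)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The constant $\min\Phi$ is a competitor, so $P$ is bounded. The upper semicontinuous regularization of $P$ is $\omega$-plurisubharmonic, and it lies below the continuous function $\Phi$. It is therefore equal to $P$.

By the assumption on $\Phi$, there is $C$ such that, for all $\theta\in\cF$ and $Z\in\fk$,
\begin{equation}\label{eqn-differences}
\Phi(e^Z\theta)\le\Phi(\theta)+C|Z|,\qquad\tfrac12\bigl(\Phi(e^Z\theta)+\Phi(e^{-Z}\theta)\bigr)\le\Phi(\theta)+C|Z|^2.
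\end{equation}
Since $K$ acts holomorphically and preserves $\omega$, the functions
$$
P(e^Z\cdot)-C|Z|\qquad\mbox{and}\qquad\tfrac12\bigl(P(e^Z\cdot)+P(e^{-Z}\cdot)\bigr)-C|Z|^2
$$
are $\omega$-plurisubharmonic. They lie below $\Phi$, hence below $P$. So $P$ satisfies \eqref{eqn-differences} too. As $K$ is transitive, the first inequality shows that $P$ is Lipschitz.

Work in a chart, and let $z$ be a point and $v$ a small vector. There is $Z\in\fk$ with $|Z|\le C'|v|$ and $e^{\pm Z}z=z\pm v+O(|v|^2)$. The second inequality and the Lipschitz bound give
$$
P(z+v)+P(z-v)-2P(z)\le C''|v|^2 .
$$
The distributional Hessian of $P$ is thus bounded above. Its trace is bounded below, because $P$ is $\omega$-plurisubharmonic. So the Hessian is bounded, which proves (1). Item (3) follows from (a) and (b).

Suppose that $P(\theta)<\Phi(\theta)$, and let $k$ be a potential of $\omega$ near $\theta$. Apply (c) to $w=P+k$ on a small ball centred at $\theta$. By the maximum principle and continuity, $\tilde w-k\le\Phi$ on the ball if its radius is small enough. Then $\tilde w-k$, extended by $P$ outside the ball, is a competitor. Hence $\tilde w=w$, and (2) follows from (a).
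\end{proof}

\section{Convex sets and spheres in $\R^4$}\label{app-convex}

The following lemma plays the role of the estimate on normal fibres in \cite{Han-Xu}. We denote by $S_\rho$ the sphere of radius $\rho$ about the origin of $\R^4$.

\begin{lemma}\label{lem-convex}
Let $C\subset\R^4$ be closed and convex, and let $a(\rho)$ be the area of $S_\rho\setminus C$. Then $\rho^{-3/2}a(\rho)$ is nondecreasing on $(0,+\infty)$.
\end{lemma}
\begin{proof}
The case $C=\emptyset$ is clear. Otherwise, let $\rho_0$ be the distance from $0$ to $C$. For $0<\rho\le\rho_0$ we have $a(\rho)=2\pi^2\rho^3$. If $\rho_0>0$, then $C$ lies in a half-space tangent to $S_{\rho_0}$, so $a$ is continuous at $\rho_0$. It remains to consider $\rho>\rho_0$.

Let $y_0$ be the point of $C$ nearest to the origin. For a unit vector $e$, the ray $y_0+\R_+e$ meets $S_\rho$ at a single point $y_0+te$. Let $2\ell$ be the length of the chord cut by $S_\rho$ on the line $y_0+\R e$. Then
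$$
t<2\ell,\qquad\ell\le\rho,\qquad\frac{dt}{d\rho}=\frac{d\ell}{d\rho}=\frac\rho\ell .
$$
When $S_\rho$ is parametrized by $e$, its area element is $(t^3\rho/\ell)\,de$. We compute
$$
\frac{d}{d\rho}\log\frac{t^3\rho}{\ell}=\frac{3\rho}{t\ell}+\frac1\rho-\frac{\rho}{\ell^2}\ \ge\ \frac{\rho}{2\ell^2}+\frac1\rho\ \ge\ \frac{3}{2\rho}.
$$
So $\rho^{-3/2}$ times the area element is nondecreasing in $\rho$, for each $e$. By convexity, a ray issued from $y_0$ does not return to $C$ once it has left it. The set of $e$ such that $y_0+te\notin C$ is therefore nondecreasing in $\rho$ as well. Integrating over this set proves the lemma.
\end{proof}

\end{document}
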